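# Relative Rigid Cohomology of Proper Smooth Families via Tubes of Varying Radius

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of Shiho's theorem on the coherence and the overconvergence of relative rigid cohomology for proper smooth families with a log smooth compactification. The de Rham cohomology of a tube does not change when its radius is decreased, while restriction to a smaller tube is compact in a cohomological sense. Finiteness follows by the argument of Cartan and Serre. This uses neither crystalline cohomology nor the log structure, so it applies to every proper smooth family and every overconvergent coefficient.

## Introduction

Let $k$ be a field of characteristic $p>0$ and let $f:X\to Y$ be a proper smooth morphism of $k$-varieties. Berthelot [Be1, 4.3] conjectured that the relative rigid cohomology sheaves of $f$ are coherent and come from overconvergent $F$-isocrystals on $Y$. He and Tsuzuki [Ts] proved this for families which lift to characteristic zero.

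The main theorems of Shiho [Sh1, 5.13–5.15] do without a lift. They assume that $f$ has a proper, log smooth, integral compactification "having log smooth parameter", and that the coefficient extends to a locally free log convergent isocrystal. The proof starts from the finiteness of log crystalline cohomology and carries it through log convergent and log analytic cohomology to rigid cohomology.

Later proofs go further by using more machinery. The sequel [Sh2] compares six cohomology theories and uses alterations. Caro proved a version for arithmetic $\mathcal D$-modules; see the survey [La]. Ertl and Vezzani [EV] treated the constant coefficient by means of rigid analytic motives and solid modules. Qin [Q] treated arbitrary overconvergent isocrystals on varieties by means of a six-functor formalism for analytic stacks. Qin also reports an independent proof by D'Addezio through edged crystalline cohomology, which we have not seen. Thus the truth of the conjecture is not new.

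The aim of this paper is a direct proof within classical rigid geometry. Beyond the foundations of rigid cohomology, its tools are Newton's method, the integration of power series, the open mapping theorem, and the finiteness of coherent cohomology of proper schemes. It gives the strong form [Sh1, Conjecture 5.3] of the conjecture, without Frobenius structure, over an arbitrary formal base.

The paper is organized as follows. In Section 1, we use smoothness to show that the cohomology of a tube is independent of its radius. In Section 2, we use properness to deduce that it is finite, and we prove flat base change. In Section 3, we obtain the coherence and the overconvergence of relative rigid cohomology, and the Frobenius structure of [Sh1, 5.16]. In Section 4, we prove the two remaining assertions of Shiho's main theorems, whose statements involve log structures: the comparison isomorphism in [Sh1, 5.13] and the uniqueness in [Sh1, 5.14]. We take from [Sh1] only the definitions of the objects in these statements. Its intermediate results on log crystalline and log convergent cohomology are neither used nor reproved.

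Several ideas are borrowed. The compactness argument is that of Cartan–Serre [CS] and Kiehl [Ki1]. Varying the radius is the theme of [Sh2], the closest earlier work, where it serves to reach crystalline cohomology. Proposition 1.2 is a quantitative relative of Berthelot's fibration theorems [Be2]. The integral models in Section 2 are Ogus's enlargements, and the stable lattice is constructed by the method of Gabber and Ogus ([Og1], [Og2]; compare [Sh1, 1.23]). The homotopy between Čech nerves is familiar from Čech–Alexander complexes (see for example [BdJ]). The passage from coherence and base change to an isocrystal follows [Ts]. The last step of Theorem 4.2 follows the end of the proof of [Sh1, 5.13].

## Convention

(1) The field $k$ need not be perfect. We fix a Cohen ring $W$ of $k$, with fraction field $K$. Unless stated otherwise, formal schemes are $p$-adic, separated and topologically of finite type over $W$. The letters $\theta,\eta,\lambda$ denote elements of $p^{\mathbb Q}\cap(0,1)$. We write $D^r(\eta)$ and $D^r(1)$ for open polydiscs.

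Let $\overline Z$ be a closed subscheme of an affine formal scheme $\mathcal Z$, with ideal $J\ni p$. Then $[\overline Z]_\eta$ (resp. $]\overline Z[_\eta$) is the locus in $\mathcal Z_K$ where all elements of $J$ have absolute value $\le\eta$ (resp. $<\eta$). It is affinoid (resp. quasi-Stein), so coherent sheaves on it have no higher cohomology [Ki2]. The $[\overline Z]_\eta$ form an admissible covering of the tube $]\overline Z[$.

(2) A *pair* $(Z,\overline Z)$ is an open immersion of separated $k$-schemes of finite type. A *triple* $\mathfrak Z=(Z,\overline Z,\mathcal Z)$ is a pair with a closed immersion of $\overline Z$ into a formal scheme. A morphism of triples $\mathfrak Z'\to\mathfrak Z$ is *smooth* if $\mathcal Z'\to\mathcal Z$ is smooth near $Z'$.

A morphism of pairs $f:(X,\overline X)\to(Y,\overline Y)$ is a *proper smooth family* if $\overline X\to\overline Y$ is proper, $f^{-1}(Y)=X$, and $X\to Y$ is smooth. This notion is stable under base change by any morphism of pairs.

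(3) Let $\mathfrak Z$ be a triple with $\mathcal Z$ affine, and let $g_1,\dots,g_m$ be functions on $\mathcal Z$ which cut out $\overline Z\setminus Z$ in $\overline Z$. For a rigid space $T$ over $]\overline Z[$, put
$$T^\lambda=\{\max_j|g_j|\ge\lambda\}\overset{j_\lambda}{\hookrightarrow}T,\qquad j^\dagger=\varinjlim_{\lambda\to1}j_{\lambda*}j_\lambda^{-1}.$$
We use the following standard facts ([Be2, §§1.2, 2.1], [LS, Chapters 3, 5]).

- The functor $j^\dagger$ is exact. If $T$ is quasi-compact and separated, then $H^q(T,j^\dagger\mathcal M)=\varinjlim_\lambda H^q(T^\lambda,\mathcal M)$.
- Coherent $j^\dagger\mathcal O$-modules on $]\overline Z[$, their morphisms, and equalities between morphisms all come from coherent modules on some strict neighborhood of $]Z[$. For each $\eta$, a strict neighborhood contains $[\overline Z]_\eta^\lambda$ for $\lambda$ close to $1$.
- If $T$ is an affinoid whose image misses $]Z[$, then $T^\lambda$ is empty for $\lambda$ close to $1$. This is the maximum principle.

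(4) Let $(X,\overline X)$ be a pair over a triple $(S,\overline S,\mathcal S)$. An overconvergent isocrystal $\mathcal E$ on $(X,\overline X)/\mathcal S_K$ assigns a coherent $j^\dagger\mathcal O$-module $\mathcal E_{\mathfrak Z}$, compatibly with pull-back, to each triple $\mathfrak Z$ over $\mathcal S$ whose pair is mapped to $(X,\overline X)$. It is equivalent to give these data on the triples smooth over $\mathcal S$. On such triples $\mathcal E_{\mathfrak Z}$ has an integrable connection, and the pull-back isomorphisms are horizontal.

To define $Rf_{(X,\overline X)/\mathcal S,\mathrm{rig}*}\mathcal E$, embed a Zariski hypercovering of $\overline X$ in a simplicial triple smooth over $\mathcal S$, and push the relative de Rham complex forward to $]\overline S[$. The result is functorial and independent of the choices. Étale hypercoverings give the same result, a fact needed only in Section 4. For all this, see [CT, §§9, 10].

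## 1. De Rham cohomology of tubes (I)

In this section, we introduce the de Rham complex of the tube of radius $\eta$ and prove that its cohomology does not depend on $\eta$.

In Sections 1 and 2, $(Y,\overline Y,\mathcal Y)$ is a triple with $\mathcal Y=\operatorname{Spf}R_0$. We write $I$ for the ideal of $\overline Y$, choose $g_1,\dots,g_m\in R_0$ as in Convention (3), and fix $\theta$. We are given a proper smooth family $f:(X,\overline X)\to(Y,\overline Y)$ and an overconvergent isocrystal $\mathcal E$ on $(X,\overline X)/\mathcal Y_K$.

Take a finite affine open covering $\overline X=\bigcup U_i$ and closed immersions of the $U_i$ into formal affine spaces $\mathcal P_i$ over $\mathcal Y$. For $\mathbf i=(i_0,\dots,i_n)$, the intersection $U_{\mathbf i}=\bigcap_a U_{i_a}$ is closed in $\mathcal P_{\mathbf i}=\prod_a\mathcal P_{i_a}$. Disjoint unions over all $\mathbf i$ give a simplicial closed immersion $U^{(\bullet)}\hookrightarrow\mathcal P^{(\bullet)}$, with projections $p_0,\dots,p_n:\mathcal P^{(n)}\to\mathcal P^{(0)}$.

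Represent $\mathcal E$, on strict neighborhoods, by a coherent sheaf $E$ with integrable connection and a horizontal isomorphism $\epsilon:p_1^*E\to p_0^*E$. Given $\eta$, and for $\lambda$ close to $1$, the sheaf $E$ is defined on $[U^{(0)}]^\lambda_\eta$, the map $\epsilon$ is defined on $[U^{(1)}]^\lambda_\eta$, and the cocycle condition holds on $[U^{(2)}]^\lambda_\eta$. Then $\epsilon$ identifies all the $p_a^*E$ on $[U^{(n)}]^\lambda_\eta$, for every $n$. We denote this sheaf again by $E$, and its relative de Rham complex by $\mathrm{DR}$.

Let $V=\operatorname{Sp}A$ be an affinoid with a morphism to $[\overline Y]_\theta^\lambda$. A subscript $V$ denotes base change along $V\to\mathcal Y_K$. Put
$$C_\eta(A)=\operatorname{Tot}\Gamma(\,]U^{(\bullet)}[_{\eta,V},\mathrm{DR}).$$
This is a complex of Fréchet $A$-modules, and it computes the hypercohomology of $\mathrm{DR}$.

**Lemma 1.1.** *Let $Z$ be quasi-Stein and smooth over $V$, and let $F$ be a coherent sheaf on $Z$ with an integrable connection relative to $V$. For $0<\eta\le1$, the projection and the zero section induce mutually inverse isomorphisms between the de Rham cohomology of $F$ and that of its pull-back to $Z\times D^r(\eta)$. The same holds if $Z$ is log smooth and log differentials are used on $Z$.*

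*Proof.* By induction we may assume $r=1$. A form on the product is a series $\sum t^\nu a_\nu+\sum t^\nu dt\wedge b_\nu$, where $a_\nu,b_\nu$ are forms on $Z$. The required homotopy sends it to $\sum t^{\nu+1}b_\nu/(\nu+1)$, which converges on the same open disc. ∎

**Proposition 1.2.** *Let $\theta<\eta_-\le\eta_+<1$. If $\lambda$ is close enough to $1$, then the restriction $C_{\eta_+}(A)\to C_\eta(A)$ is a quasi-isomorphism for every $\eta\in[\eta_-,\eta_+]$ and every affinoid $V=\operatorname{Sp}A$ over $[\overline Y]^\lambda_\theta$.*

*Proof.* It suffices to treat each tube $]U_{\mathbf i}[_{\eta,V}$, with one $\lambda$ for all $\mathbf i$. Suppose that $i_a=i_b$ with $a<b$, and let $\mathbf i'$ be obtained by deleting $i_b$. Subtracting the coordinates of the $a$-th factor from those of the $b$-th gives
$$]U_{\mathbf i}[_\eta\;=\;]U_{\mathbf i'}[_\eta\times D^r(\eta),$$
and $E$ comes from the first factor. By Lemma 1.1, only the finitely many tuples without repetition need to be considered.

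Fix one of them and put $U=U_{\mathbf i}$. Let $B=R_0\langle x_1,\dots,x_n\rangle$ be the ring of $\mathcal P_{\mathbf i}$. Write the ideal of $U$ as $J=IB+(h_1,\dots,h_s)$, where the $h_k$ are polynomials.

*Step 1: the choice of $\lambda$.* Since $X\to Y$ is smooth, $U\cap X$ is a finite union of principal open subsets $\{e\ne0\}$ of $U$, with $e\in B$, having the following property. On $\{e\neq0\}$, the map $d$ identifies $J/(J^2+IB)$ with a direct summand, of constant rank $c=c(e)$, of the free module on $dx_1,\dots,dx_n$.

Consider all $\alpha=(e,\Delta)$, where $\Delta$ is a $c\times c$ minor of $(\partial h_k/\partial x_l)$. Let $k_1,\dots,k_c$ be its rows and put $h_\alpha=(h_{k_1},\dots,h_{k_c})$. Let $\Delta_{kj}$ be obtained from $\Delta$ by putting row $k$ in place of row $k_j$. The minors of size $c+1$ vanish on $\{e\neq 0\}$, so Cramer's rule gives $\Delta\,dh_k=\sum_j\Delta_{kj}\,dh_{k_j}$ there. After replacing each $e$ by a power, we get
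$$e\Big(\Delta h_k-\sum_j\Delta_{kj}h_{k_j}\Big)\in J^2+IB.\tag{1.1}$$

The open sets $\{e\Delta\ne0\}$ cover $U\cap X$. So for some $N\ge 1$, every $g_j^N$ lies in the ideal generated by $J$ and the $e\Delta$. Put $\mu=\lambda^N$. Take $\lambda$ so close to $1$ that
$$\eta_+<\mu^2,\qquad\theta<\mu\eta_-,$$
and that $(E,\epsilon)$ is defined on the closed tubes of radius $\sqrt{\eta_+}$.

*Step 2: a covering.* On the closed unit polydisc over $V$, put $\delta=\max_k|h_k|$. Thus $]U[_{\eta,V}=\{\delta<\eta\}$. Let $\Sigma_\alpha$ be the affinoid subdomain of the polydisc defined by
$$|e\Delta|\ge\mu,\qquad|\Delta'|\le|\Delta|\ \text{ for every }c\times c\text{ minor }\Delta'.$$
These sets cover $]U[_{\eta_+,V}$. Indeed, at a point of this tube some $|g_j^N|$ is $\ge\mu$, while the elements of $J$ have absolute value $<\mu$. So some $|e\Delta|$ is $\ge\mu$, and we may take $\Delta$ to be the largest minor of its size.

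Moving a point by less than $\mu$ in the $x$-coordinates changes each element of $B$ by less than $\mu$. Since $|\Delta|\ge|e\Delta|\ge\mu$ on $\Sigma_\alpha$, every $\Sigma_\alpha$ is stable under such moves.

On $\Sigma_\alpha$, (1.1) gives $\delta\le\max(|h_\alpha|,\delta^2/\mu,\theta/\mu)$. Therefore
$$\delta\le\max(|h_\alpha|,\theta/\mu)\quad\text{at every point of }\Sigma_\alpha\text{ where }\delta<\mu.\tag{1.2}$$

By the Čech spectral sequence, it now suffices to prove the following. Let $\Sigma$ be the intersection of $\Sigma_\alpha$ with some other members of the covering. Then the de Rham cohomology of $\Sigma(\eta)=\Sigma\cap\{\delta<\eta\}$ does not depend on $\eta\in[\eta_-,\eta_+]$.

*Step 3: Newton's method.* Let $x\in\Sigma(\eta)$ and $u\in D^c(\eta)$ be points with values in an affinoid algebra. We solve $h_\alpha(x+v)=u$, where $v$ moves only the $c$ coordinates which index the columns of $\Delta$. The equation reads
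$$v=M^{-1}\big(u-h_\alpha(x)-Q(v)\big).$$
Here $\det M=\Delta(x)$, so $|M^{-1}|\le\mu^{-1}$. The polynomial $Q$ has no terms of degree $<2$, and its coefficients have absolute value $\le1$.

For $\eta_+/\mu\le r<\mu$, the right side is a contraction of $\{|v|\le r\}$ for the supremum norm. So there is a unique solution with $|v|<\mu$, and it satisfies $|v|\le\eta_+/\mu$. (If the algebra is not reduced, solve in its reduction. The solution lifts uniquely because $\Delta$ is invertible.)

Put $\phi(x,u)=x+v$. This point lies in $\Sigma$ and has $\delta<\mu$. By (1.2), it therefore has $\delta\le\max(|u|,\theta/\mu)<\eta$.

Let $\Sigma_0=\Sigma\cap\{h_\alpha=0,\ \delta\le\theta/\mu\}$. It is affinoid, smooth over $V$, and independent of $\eta$. By the uniqueness just proved,
$$\phi:\Sigma_0\times D^c(\eta)\longrightarrow\Sigma(\eta)$$
is an isomorphism, with inverse $x\mapsto(\phi(x,0),h_\alpha(x))$.

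Finally, $\eta_+/\mu<\sqrt{\eta_+}$, so the point $(p_0(x),p_0(\phi(x,0)))$ lies in $[U^{(1)}]_{\sqrt{\eta_+}}$. Hence $\epsilon$ identifies $E$, with its connection, with the pull-back of $E|_{\Sigma_0}$. By Lemma 1.1, restriction from $\Sigma(\eta)$ to $\Sigma_0$ is an isomorphism on de Rham cohomology for every $\eta$ in the interval. ∎

## 2. De Rham cohomology of tubes (II)

In this section, we first prove that $C_\eta(A)$ has finite cohomology, and then that this cohomology commutes with flat base change.

**Proposition 2.1.** *Let $\theta<\eta$. If $\lambda$ is close enough to $1$, then $H^q(C_\eta(A))$ is a finite $A$-module for every $q$ and every affinoid $V=\operatorname{Sp}A$ over $[\overline Y]^\lambda_\theta$.*

We need the following form of the theorem of Schwartz on compact operators.

**Lemma 2.2.** *Let $R$ be a $p$-adically complete Noetherian $W$-algebra. Let $L_1\to L_2\to L_3$ be maps of complexes of $p$-adically complete, $p$-torsion free $R$-modules. Fix $q$ and assume:*

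*(a) for every $a$, the image of $H^q(L_1)$ in $H^q(L_2/p^a)$ is finite over $R$;*

*(b) $H^q(L_1)[1/p]$ and $H^q(L_2)[1/p]$ have the same image in $H^q(L_3)[1/p]$.*

*Then this image is finite over $R[1/p]$.*

*Proof.* Let $Z_s$ be the module of $q$-cocycles of $L_s$. All equalities and inclusions below are understood in $L_3$. The triples
$$(z_2,z_1,c)\in(Z_2\oplus Z_1\oplus L_3^{q-1})[1/p]\quad\text{with}\quad z_2=z_1+dc$$
form a Banach space. By (b), it maps onto $Z_2[1/p]$. The open mapping theorem gives an $a$ such that $p^aZ_2\subset Z_1+dL_3$.

By (a), and because $L_2$ is torsion free, there is a finite submodule $F\subset Z_1$ with $Z_1\subset F+dL_2+p^{a+1}Z_2$. So each $z\in p^aZ_2$ can be written as $f_0+dc_0+pz'$, with $f_0\in F$, $c_0\in L_3$ and $z'\in p^aZ_2$. Iterating gives $z=\sum p^\nu f_\nu+d\sum p^\nu c_\nu\in F+dL_3$. ∎

*Proof of Proposition 2.1.* Choose $l$ such that $\rho=|p|^{1/l}$ satisfies $\rho^3>\theta$. Take $\lambda$ as in Proposition 1.2, for an interval containing $\eta$, $\rho^3$ and $\sqrt\rho$.

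Finiteness can be checked after a finite extension of $K$. So we may assume that $A$ contains an element $\varpi$ with $\varpi^l=p$. Choose $R\subset A$ topologically of finite type over $W$, with $R[1/p]=A$, containing $\varpi$ and the image of $R_0$. Replace $\overline X$, $U^{(\bullet)}$ and $\mathcal P^{(\bullet)}$ by their base changes to $R$.

*Step 1: integral models.* Let $B$ be the ring of $\mathcal P^{(n)}$ and $J$ the ideal of $U^{(n)}$. For $s=1,2,3$, let $T_s^{(n)}$ be the formal spectrum of the $p$-adic completion of $B[J/\varpi^s]\subset B[1/p]$. Its generic fiber is $[U^{(n)}]_{\rho^s,V}$. A morphism from a $W$-flat formal scheme $T$ to $\mathcal P^{(n)}$ factors through $T_s^{(n)}$, necessarily uniquely, if and only if $J\mathcal O_T\subset\varpi^s\mathcal O_T$. We write $T^{(n)}=T_1^{(n)}$ and $T^{(0)}=\coprod_i T_{(i)}$.

Let $\mathcal C$ be the following category, with the evident morphisms. An object is an affine $W$-flat formal $R$-scheme $T$, together with a closed subscheme $\overline T$ whose ideal $J_T$ satisfies $p\in J_T\subset\varpi\mathcal O_T$, and an $R$-morphism $\overline T\to\overline X$. We write $T|_{U_i}$ for the affine open subobject lying over $U_i$.

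Each $T_s^{(n)}$ is an object, with $J_T=J\mathcal O_T$. A morphism $T\to T^{(n)}$ in $\mathcal C$ is the same as an $R$-morphism $T\to\mathcal P^{(n)}$ which restricts to an $\overline X$-morphism $\overline T\to U^{(n)}$. We have three consequences.

(i) $T^{(n)}$ is the $(n+1)$-fold product of $T^{(0)}$ in $\mathcal C$.

(ii) For every object $T$ there is a morphism $\xi:T|_{U_i}\to T_{(i)}$, obtained by lifting the coordinates of $\mathcal P_i$.

(iii) The projections $T^{(1)}\to T^{(0)}$ are flat, and $T^{(2)}=T^{(1)}\times_{T^{(0)}}T^{(1)}$ as formal schemes.

To see (iii), note that a $W$-flat point of $T^{(n)}$ is a tuple of points of $T^{(0)}$ which induce the same map to $\overline X$ modulo $\varpi$. So the component $(j,i)$ of $T^{(1)}$ is an affine space over $T_{(j)}|_{U_i}$, with coordinates $(x-\xi)/\varpi$, where $x$ denotes the coordinates of $\mathcal P_i$. This proves flatness. The two sides of the asserted equality are then $W$-flat and have the same $W$-flat points.

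*Step 2: a stable lattice.* Let $T$ be an object which admits a morphism to $T^{(0)}$, and let $E(T)$ be the module of sections on $T_K$ of the pull-back of $E$. Two such morphisms define a morphism to $T^{(1)}$. So $\epsilon$ makes $E(T)$ independent of the choice and functorial in $T$.

A *lattice* is a finite $\mathcal O(T)$-submodule which spans $E(T)$ over $K$. The pull-back of a lattice is the lattice generated by its image. Choose a lattice $\Lambda'\subset E(T^{(0)})$ and put
$$\Lambda=\operatorname{Ker}\big(p_1^*:E(T^{(0)})\to E(T^{(1)})/p_0^*\Lambda'\big).$$
Restriction to the diagonal shows that $\Lambda\subset\Lambda'$. The target is $p$-power torsion, so $\Lambda$ is a lattice.

For $b=0,1$, base change this kernel along the flat map $p_b:T^{(1)}\to T^{(0)}$. By (iii), the maps $p_{0,b+1}$ and $p_{12}$ identify $T^{(2)}$ with $T^{(1)}\times_{p_1,T^{(0)},p_b}T^{(1)}$. The completion in this fiber product does not affect tensor products with a $p$-power torsion module. So we obtain
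$$p_b^*\Lambda=\operatorname{Ker}\big(p_{12}^*:E(T^{(1)})\to E(T^{(2)})/p_0^*\Lambda'\big).$$
The right side does not involve $b$. Hence $p_0^*\Lambda=p_1^*\Lambda$, and the pull-back $\Lambda(T)\subset E(T)$ of $\Lambda$ is independent of the morphism $T\to T^{(0)}$.

Let $\Lambda^r(T)$ be the image of $\Lambda(T)\otimes\Omega^r_{T/R}$ in $E(T)\otimes\Omega^r_{T/R}$. Choose $c\ge2$ such that $\varpi^c\nabla\Lambda\subset\varpi^2\Lambda^1(T^{(0)})$. By the Leibniz rule, $\varpi^c\nabla\Lambda^r(T)\subset\varpi^2\Lambda^{r+1}(T)$ for all $T$ and $r$. Put
$$L_s=\operatorname{Tot}\big(\Lambda^\bullet(T_s^{(\bullet)}),\ \varpi^c\nabla\big)\qquad(s=1,2,3).$$
After multiplying $r$-forms by $\varpi^{-cr}$, we see that $L_s[1/p]$ computes the de Rham cohomology of $[U^{(\bullet)}]_{\rho^s,V}$.

*Step 3: compactness.* Put $\mathfrak a=\varpi\mathcal O_T+\varpi^{-1}J_T$. This ideal is functorial in $T$ and contains $J_T$. On $T_2^{(n)}$ it equals $(\varpi)$. On $T^{(n)}$, the ring $\mathcal O(T^{(n)})/\mathfrak a$ is a quotient of $\mathcal O(U^{(n)})$.

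The map $\varpi^c\nabla$ sends $\mathfrak a^a\Lambda^r$ into $\mathfrak a^{a+1}\Lambda^{r+1}$, again by the Leibniz rule. So the $\mathfrak a^aL_1$ are subcomplexes of $L_1$. The $a$-th graded piece is the sum over $r$ of the shifted Čech complexes $G(T^{(\bullet)})[-r]$, where
$$G(T)=\mathfrak a^a\Lambda^r(T)/\mathfrak a^{a+1}\Lambda^r(T).$$
We claim that $G(T^{(\bullet)})$ has finite cohomology over $R$.

The functor $G$ is compatible with passage to affine open subsets, so it defines a coherent sheaf on each $\overline T^{(n)}$. Let $\mathcal G^n$ be its direct image on $\overline X$. This is quasi-coherent and acyclic, because $\overline T^{(n)}$ is affine and $\overline X$ is separated. Thus $G(T^{(\bullet)})=R\Gamma(\overline X,\mathcal G^\bullet)$.

The complex $\Gamma(U_i,\mathcal G^\bullet)$ is obtained by applying $G$ to the Čech nerve of $T^{(0)}|_{U_i}$. This object contains $T_{(i)}$, and it maps to $T_{(i)}$ by (ii). Any two morphisms $u,v$ between two objects induce homotopic maps of Čech nerves, through the maps $u\times\dots\times u\times v\times\dots\times v$. So $\Gamma(U_i,\mathcal G^\bullet)$ is homotopy equivalent, $\mathcal O(U_i)$-linearly, to $G$ applied to the Čech nerve of $T_{(i)}$.

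The terms of this last complex are finite over $\mathcal O(U_{(i,\dots,i)})=\mathcal O(U_i)$. Therefore $\mathcal G^\bullet$ has coherent cohomology sheaves. Since $\overline X$ is proper over $R$, the claim follows.

Consequently $H^q(L_1/\mathfrak a^aL_1)$ is finite over $R$ for all $q$ and $a$. The map $L_1\to L_2/\varpi^a$ factors through $L_1/\mathfrak a^aL_1$. So condition (a) of Lemma 2.2 holds.

*Step 4: conclusion.* Write $H(\cdot)$ and $H[\cdot]$ for the $q$-th de Rham cohomology of the open and the closed simplicial tube of a given radius. Consider the restriction maps
$$H(\sqrt\rho)\to H[\rho]\to H[\rho^2]\to H(\rho^2)\to H[\rho^3]\to H(\rho^3).$$
By Proposition 1.2, the maps between the three open terms are bijective. So both $H[\rho]$ and $H[\rho^2]$ map onto $H(\rho^2)$, which injects into $H[\rho^3]$. This gives condition (b). Lemma 2.2 shows that $H(\rho^2)\cong H^q(C_\eta(A))$ is finite over $A$. ∎

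**Proposition 2.3.** *In the situation of Proposition 2.1, let $A\to A'$ be a flat map of affinoid algebras. Then $H^q(C_\eta(A))\otimes_AA'\to H^q(C_\eta(A'))$ is bijective for all $q$.*

*Proof.* Write $C=C_\eta$ and $H^q=H^q(C(A))$. Choose a surjection $A''=A\langle y_1,\dots,y_r\rangle\to A'$.

First we treat $A\to A''$. Cocycles which generate $H^q$ give a surjection from $A^b\oplus C^{q-1}(A)$ onto the space of $q$-cocycles. It is open, by the open mapping theorem. The inverse image of the coboundaries is $N\oplus C^{q-1}(A)$, where $N$ is a submodule of $A^b$ and is therefore closed. So the coboundaries are closed, and $H^q=A^b/N$ topologically.

The terms of $C(A'')$ arise from those of $C(A)$ by the functor
$$F\mapsto F\langle y\rangle=\Big\{\sum c_\nu y^\nu:\ c_\nu\in F,\ c_\nu\to0\Big\}.$$
This functor preserves short exact sequences of Fréchet spaces, since null sequences lift along open surjections. Hence
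$$H^q(C(A''))=H^q\langle y\rangle=H^q\otimes_AA''.\tag{2.1}$$

Next we treat $A''\to A'$. Both rings are flat over $A$. For each maximal ideal $\mathfrak m$ of $A$, the Tate algebra $A''/\mathfrak mA''$ has global dimension $r$. It follows that $\operatorname{Tor}^{A''}_i(A',\kappa)=0$ for $i>r$ and for the residue field $\kappa$ of every maximal ideal of $A''$. So $A'$ has a bounded resolution $P$ by finite projective $A''$-modules. Since $P$ is also an $A$-flat resolution of an $A$-flat module,
$$P\otimes_AN\ \text{ is a resolution of }\ A'\otimes_AN\quad\text{for every $A$-module }N.\tag{2.2}$$

Let $M$ be a finite module over an affinoid $A$-algebra $B$. We claim that $P\otimes_{A''}M\langle y\rangle$ is a resolution of $M\widehat\otimes_AA'$. Its zeroth homology is this module, and its higher homology modules are finite over $B\langle y\rangle$.

Let $\mathfrak n$ be a maximal ideal of $B$. Then $M/\mathfrak n^\nu M$ is finite over $K$, so the reduction of our complex modulo $\mathfrak n^\nu$ is $P\otimes_AM/\mathfrak n^\nu M$. By (2.2) it has no higher homology. Passing to the limit, the $\mathfrak n$-adic completions of the higher homology modules vanish. Every maximal ideal of $B\langle y\rangle$ contains some $\mathfrak n$, so the claim follows.

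Apply the claim to the sheaves $E\otimes\Omega^i$, and take sections on the quasi-Stein tubes. We find that $P\otimes_{A''}C^m(A'')$ resolves $C^m(A')$ for each $m$. As $P$ is bounded, $P\otimes_{A''}C(A'')\to C(A')$ is a quasi-isomorphism. By (2.1) and (2.2), the $q$-th cohomology of its source is $H^q\otimes_AA'$. ∎

## 3. Relative rigid cohomology

In this section, we let the radius tend to $1$ and deduce the main results. We begin with the lemma which exchanges the limits in $\eta$ and $\lambda$.

**Lemma 3.1.** *Let $\mathcal Y$ be affine and let $T$ be a separated rigid space over $]\overline Y[$, or a simplicial one. Suppose that $T$ is admissibly covered by quasi-compact open subspaces $T[\eta]$, for $\theta<\eta<1$. Let $T(\eta)$ be open subspaces with $T[\eta']\subset T(\eta)\subset T[\eta]$ whenever $\eta'<\eta$. Let $\mathcal K$ be a complex of sheaves in degrees $\ge0$, defined on each $T[\eta]^\lambda$ for $\lambda$ close to $1$. Assume that, for all $q$, the restriction maps between the groups*
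$$H^q(\eta)=\varinjlim_\lambda H^q(T(\eta)^\lambda,\mathcal K)$$
*are bijective. Then restriction gives $H^q(T,j^\dagger\mathcal K)\cong H^q(\eta)$.*

*Proof.* We have $H^q(T[\eta],j^\dagger\mathcal K)=\varinjlim_\lambda H^q(T[\eta]^\lambda,\mathcal K)$. This projective system in $\eta$ is interleaved with the constant system $H^q(\eta)$. So it has the same limit, and its $\varprojlim^1$ vanishes. The Milnor exact sequence for the increasing covering of $T$ gives the result. ∎

Our first main result is the following.

**Theorem 3.2.** *Let $(Y,\overline Y,\mathcal Y)$ be any triple, $f:(X,\overline X)\to(Y,\overline Y)$ a proper smooth family, and $\mathcal E$ an overconvergent isocrystal on $(X,\overline X)/\mathcal Y_K$.*

*(1) For every $q$, $R^qf_{(X,\overline X)/\mathcal Y,\mathrm{rig}*}\mathcal E$ is a coherent $j^\dagger\mathcal O_{]\overline Y[}$-module.*

*(2) Its formation commutes with base change by any smooth morphism of triples $u:(Y',\overline Y',\mathcal Y')\to(Y,\overline Y,\mathcal Y)$.*

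*Proof.* (1) We may assume that $\mathcal Y$ is affine, and work on $[\overline Y]_\theta$. Fix $\eta>\theta$ and let $\pi:\,]U^{(\bullet)}[_\eta\to\mathcal Y_K$ be the projection. For $\lambda$ close to $1$, Propositions 2.1 and 2.3 show that $\operatorname{Sp}A\mapsto H^q(C_\eta(A))$ defines a coherent sheaf $\mathcal M^q$ on $[\overline Y]_\theta^\lambda$. This sheaf is $R^q\pi_*\mathrm{DR}$.

Let $V\subset[\overline Y]_\theta$ be an open affinoid. Apply Lemma 3.1 to $T=\,]U^{(\bullet)}[_V$ and its closed and open tubes. The hypothesis follows from Proposition 1.2, applied to a finite affinoid covering of each $V^\lambda$ and to its intersections. We obtain
$$H^q(V,Rf_{(X,\overline X)/\mathcal Y,\mathrm{rig}*}\mathcal E)\cong\varinjlim_\lambda H^q(V^\lambda,R\pi_*\mathrm{DR})=H^q(V,j^\dagger R\pi_*\mathrm{DR}).$$
Sheafifying, and using the exactness of $j^\dagger$, gives
$$R^qf_{(X,\overline X)/\mathcal Y,\mathrm{rig}*}\mathcal E\cong j^\dagger\mathcal M^q\quad\text{on }[\overline Y]_\theta.\tag{3.1}$$

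(2) We may assume that $\mathcal Y'$ is affine too, and use the base change of $U^{(\bullet)}\hookrightarrow\mathcal P^{(\bullet)}$. The map $u_K$ sends $[\overline Y']_\theta$ to $[\overline Y]_\theta$. Since $\eta>\theta$, the new tubes of radius $\eta$ over $[\overline Y']_\theta$ are the base changes of the old ones.

In $[\overline Y']_\theta$, consider the non-smooth locus of $u_K$ and the locus $\max_j|g_j|\le\lambda$. Both are affinoids which miss $]Y'[$. So for $\lambda'$ close to $1$, the map $u_K$ sends $[\overline Y']^{\lambda'}_\theta$ smoothly to $[\overline Y]^\lambda_\theta$. There $\mathcal M^q$ commutes with base change, by Proposition 2.3. The isomorphism (3.1) is given by restriction maps, so it is compatible with the base change maps. Applying $j^\dagger$ finishes the proof. ∎

Now let $(S,S,\mathcal S)$ be a triple, $f:(X,\overline X)\to(Y,\overline Y)$ a proper smooth family over $(S,S)$, and $\mathcal E$ an overconvergent isocrystal on $(X,\overline X)/\mathcal S_K$. A *test triple* is a triple $\mathfrak Z$ smooth over $(S,S,\mathcal S)$, with a morphism $(Z,\overline Z)\to(Y,\overline Y)$ over $(S,S)$. Fix $q$ and put
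$$\mathcal H(\mathfrak Z)=R^qf_{(X\times_YZ,\ \overline X\times_{\overline Y}\overline Z)/\mathcal Z,\mathrm{rig}*}\mathcal E.$$
Our second main result is Berthelot's conjecture in the form [Sh1, Conjecture 5.3], without Frobenius structure.

**Theorem 3.3.** *There is a unique overconvergent isocrystal $\mathcal F$ on $(Y,\overline Y)/\mathcal S_K$ with functorial identifications $\mathcal F_{\mathfrak Z}=\mathcal H(\mathfrak Z)$ for all test triples. In particular, its Taylor isomorphism on $\mathfrak Z$ is*
$$p_1^*\mathcal H(\mathfrak Z)\xrightarrow{\ \sim\ }\mathcal H(Z,\overline Z,\mathcal Z\times_{\mathcal S}\mathcal Z)\xleftarrow{\ \sim\ }p_0^*\mathcal H(\mathfrak Z).$$

*Proof.* The modules $\mathcal H(\mathfrak Z)$ are coherent by Theorem 3.2 (1). By Convention (4), it remains to show that $u^*\mathcal H(\mathfrak Z)\to\mathcal H(\mathfrak Z')$ is bijective for every morphism $u:\mathfrak Z'\to\mathfrak Z$ of test triples.

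Factor $u$ through its graph $\gamma:\mathfrak Z'\to(Z',\overline Z',\mathcal Z'\times_{\mathcal S}\mathcal Z)$. Both projections from the latter triple are smooth, so their base change maps are bijective by Theorem 3.2 (2). As $\gamma$ is a section of the first projection, its base change map is bijective too. Finally, $u$ is the composite of $\gamma$ and the second projection. ∎

We end this section with the Frobenius structure. Assume that $k$ is perfect and $S=\operatorname{Spec}k$. Assume also that $\mathcal S=\operatorname{Spf}O$, where $O$ is finite and totally ramified over $W$, with a lift $\sigma$ of a power $F$ of Frobenius.

As in [Sh1], we need the corresponding fact over a point. Over a perfect field, Frobenius acts bijectively on the rigid cohomology of a proper smooth variety with coefficients in a convergent $F$-isocrystal [EL, Proposition 2.1].

**Theorem 3.4.** *In this situation, a Frobenius structure on $\mathcal E$ induces a Frobenius structure on $\mathcal F$.*

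*Proof.* For a test triple $\mathfrak Z$, let $\mathfrak Z^\sigma$ be the same triple with its structure maps composed with $F$ and $\sigma$. Since $\sigma$ is an automorphism, this is again a test triple, and $(F^*\mathcal F)_{\mathfrak Z}=\mathcal H(\mathfrak Z^\sigma)$. The relative Frobenius and the Frobenius structure of $\mathcal E$ give functorial maps $\mathcal H(\mathfrak Z^\sigma)\to\mathcal H(\mathfrak Z)$. They define a morphism $\Phi:F^*\mathcal F\to\mathcal F$.

Let $y\in Y$ be a closed point and $O_y$ the unramified extension of $O$ with residue field $k(y)$. On the test triple $(y,y,\operatorname{Spf}O_y)$, the map $\Phi$ is the linearized Frobenius of $H^q_{\mathrm{rig}}(X_y,\mathcal E)$, so it is bijective.

On a general test triple, $\Phi$ comes from a map of coherent sheaves with connection on a strict neighborhood which is smooth over $K$. These sheaves are therefore vector bundles. The fiber of $\Phi$ at a point of $]Z[$ is a scalar extension of one of the bijections above. So the closed analytic subset where $\Phi$ is not bijective misses $]Z[$. By the maximum principle, $\Phi$ is an isomorphism. ∎

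## 4. Relative log analytic cohomology

In this section, we return to the logarithmic setting and complete the proofs of [Sh1, 5.13–5.15].

Let $f:(\overline X,M_{\overline X})\to(\overline Y,M_{\overline Y})$ be a proper log smooth morphism of fine log schemes. Let $Y\subset\overline Y$ and $X=f^{-1}(Y)$ be open subschemes on which the log structures are trivial. Then $(X,\overline X)\to(Y,\overline Y)$ is a proper smooth family, so Section 3 applies to it.

We first recall the log tube of a closed immersion $\overline Z\hookrightarrow\mathcal Z$ of fine log formal schemes. Étale locally, take a chart $P\to Q$ with $P^{\mathrm{gp}}\to Q^{\mathrm{gp}}$ surjective, and let $P'\subset P^{\mathrm{gp}}$ be the inverse image of $Q$. The exactification $\mathcal Z^{\mathrm{ex}}$ is the completion of $\mathcal Z'=\mathcal Z\widehat\otimes_{\mathbb Z[P]}\mathbb Z[P']$ along $\overline Z$. It is formally log étale over $\mathcal Z$, and in general it is not $p$-adic. The log tube is $]\overline Z[^{\log}=\mathcal Z^{\mathrm{ex}}_K$. It has a natural map $\varphi$ to $]\overline Z[$.

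**Lemma 4.1.** *Let $\mathcal Z$ be affine, with log structure trivial along an open subscheme $Z\subset\overline Z$. For each $\theta$, the map $\varphi$ is an isomorphism over $[\overline Z]^\lambda_\theta$ when $\lambda$ is close to $1$.*

*Proof.* The assertion may be checked after an étale covering of $\mathcal Z$. Indeed, the inverse image of an affinoid $V$ is an increasing union of affinoids. If it becomes isomorphic to $V$ after the covering, then this union is stationary. Faithfully flat descent then identifies its ring of functions with that of $V$.

So we may assume that a chart exists. Let $I$ be the ideal of $\overline Z$ in $\mathcal Z$. Write generators of $P'$ as $a_i/b$, with $a_i,b\in P$. Over $\{b\ne0\}$, the space $\mathcal Z'_K$ is the open subspace of $\mathcal Z_K$ where all $|a_i|\le|b|$.

Choose functions $c_i$ on $\mathcal Z$ which agree on $\overline Z$ with the functions $a_i/b$ on $\mathcal Z'$. Then $a_i-bc_i\in I$. The ideal of $\overline Z$ in $\mathcal Z'$ is generated by $I$ and the $a_i/b-c_i$.

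Since $b$ is invertible on $Z$, the maximum principle gives $|b|>\sqrt\theta$ on $[\overline Z]_\theta^\lambda$ for $\lambda$ close to $1$. There $|a_i/b-c_i|\le\sqrt\theta$. So all of $[\overline Z]_\theta^\lambda$ lies in the log tube. ∎

In particular, the functor $j^\ddagger=j^\dagger\varphi_*$ is exact and preserves coherence.

Now let $(\overline Y,M_{\overline Y})\hookrightarrow(\mathcal Y,M_{\mathcal Y})$ be a closed immersion, with $M_{\mathcal Y}$ fine and trivial along $Y$. Let $\mathcal E$ be a log convergent isocrystal on $\overline X/\mathcal Y$. We recall the definitions of [Sh1, §§4, 5].

Take a strict étale hypercovering $\overline X^{(\bullet)}$ of $\overline X$. Embed it in a simplicial $\mathcal P^{(\bullet)}$ which is log smooth over $\mathcal Y$ and whose log structure is trivial along $X^{(\bullet)}$. Then $\mathcal E$ has a log de Rham complex $\mathrm{DR}^{\log}$ on $]\overline X^{(\bullet)}[^{\log}$. Its derived direct image on $]\overline Y[^{\log}$ is $Rf_{\overline X/\mathcal Y,\mathrm{an}*}\mathcal E$. The overconvergent isocrystal $j^\ddagger\mathcal E$ is defined by applying $j^\ddagger$ to the realizations of $\mathcal E$. So its de Rham complex on $]\overline X^{(\bullet)}[$ is $j^\ddagger\mathrm{DR}^{\log}$.

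**Theorem 4.2.** *For every $q$, there is a canonical isomorphism*
$$j^\ddagger R^qf_{\overline X/\mathcal Y,\mathrm{an}*}\mathcal E\cong R^qf_{(X,\overline X)/\mathcal Y,\mathrm{rig}*}j^\ddagger\mathcal E,$$
*and these are coherent $j^\dagger\mathcal O_{]\overline Y[}$-modules.*

*Proof.* The right side is coherent by Theorem 3.2. For the isomorphism we may assume that $\mathcal Y$ is affine.

On the tubes of $\overline X^{(n)}$, the natural map $j^\dagger R\varphi_*\to R\varphi_*j^\dagger$ is an isomorphism. Indeed, each closed tube is covered by $\{\max_j|g_j|\ge\lambda\}$, where Lemma 4.1 applies, and $\{\max_j|g_j|\le\lambda\}$, where both sides vanish. Let $\psi:\,]\overline X^{(\bullet)}[^{\log}\to\,]\overline Y[$ be the projection. By Lemma 4.1 for $\mathcal Y$ and Convention (4), the two sides of the theorem are the $q$-th cohomology sheaves of the source and the target of
$$j^\dagger R\psi_*\mathrm{DR}^{\log}\longrightarrow R\psi_*j^\dagger\mathrm{DR}^{\log}.$$
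It suffices to show that this map is an isomorphism for each fixed simplicial degree $n$. By the same covering argument, it suffices to do so over affinoids $V\subset\,]\overline Y[$ above which $\varphi$ is an isomorphism.

Choose an affine formal model $\mathcal V\to\mathcal Y^{\mathrm{ex}}$ of $V$, with the inverse image log structure. Put
$$\overline V=\overline Y\times_{\mathcal Y^{\mathrm{ex}}}\mathcal V,\qquad U=\overline X^{(n)}\times_{\overline Y}\overline V,\qquad\mathcal Q=\mathcal P^{(n),\mathrm{ex}}\times_{\mathcal Y^{\mathrm{ex}}}\mathcal V.$$
Then $\mathcal Q$ is formally log smooth over $\mathcal V$, it has $U$ as an exact subscheme of definition, and $\mathcal Q_K=\psi^{-1}(V)$. We must show that
$$\varinjlim_\lambda H^q(\mathcal Q_K^\lambda,\mathrm{DR}^{\log})\longrightarrow H^q(\mathcal Q_K,j^\dagger\mathrm{DR}^{\log})\tag{4.1}$$
is bijective. By the Čech spectral sequence of a finite Zariski covering, we may take $U$ affine and small.

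Affine log smooth schemes lift along exact nilpotent thickenings [Ka, 3.14]. So $U$ has a log smooth $p$-adic lift $\mathcal U$ over $\mathcal V$. The lifting property of $\mathcal Q$ gives an exact closed immersion $\mathcal U\hookrightarrow\mathcal Q$ extending $U\hookrightarrow\mathcal Q$. Let $\mathfrak b$ be its ideal. The lifting property of $\mathcal U$ gives a retraction. Hence $\mathfrak b/\mathfrak b^2$ is a direct summand of $\omega^1_{\mathcal Q/\mathcal V}|_{\mathcal U}$, and we may assume that it is free.

Lifting a basis gives a surjection $\mathcal O(\mathcal U)[[t_1,\dots,t_r]]\to\mathcal O(\mathcal Q)$ which is bijective modulo $(t)^2$. By the lifting property of $\mathcal Q$, the inverse modulo $(t)^2$ lifts to a map in the opposite direction, and this map is surjective by completeness. A surjective endomorphism of a Noetherian ring is bijective, so both maps are isomorphisms.

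Thus $\mathcal Q_K=\mathcal U_K\times D^r(1)$. Since $\mathcal E$ is an isocrystal, its realization on $\mathcal Q_K$ is pulled back from $\mathcal U_K$. By Lemma 1.1, the de Rham cohomology of $\mathcal U_K^\lambda\times D^r(\eta)$ is independent of $\eta\le1$. Lemma 3.1 now shows that (4.1) is bijective. ∎

Finally, suppose that $\overline Y$ lies over a triple $(S,S,\mathcal S)$ with trivial log structure. Call a test triple *logarithmic* if it arises from a strict morphism $\overline Z\to\overline Y$ and a closed immersion of $\overline Z$ into a fine log formal scheme which is log smooth over $\mathcal S$, with log structure trivial along $Z$. These are the triples considered in [Sh1, 5.14].

**Corollary 4.3.** *Let $\mathcal E$ be a log convergent isocrystal on $\overline X/\mathcal S$, and form $\mathcal H$ with the coefficient $j^\ddagger\mathcal E$. There is a unique overconvergent isocrystal $\mathcal F$ on $(Y,\overline Y)/\mathcal S_K$ whose realization and Taylor isomorphism on every logarithmic test triple are given functorially by $\mathcal H$, as in Theorem 3.3. This description holds in fact on every test triple.*

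*Proof.* Theorem 3.3 gives everything except that the logarithmic test triples suffice for uniqueness. Let $\mathcal F'$ be another such isocrystal.

Take an affine étale covering $\overline Y_1\to\overline Y$ with charts. Generators of the charts and of the coordinate rings embed $\overline Y_1$ in a logarithmic test triple, made of affine spaces over open subsets of $\mathcal S$. The products of this triple serve in the same way for the Čech nerve of $\overline Y_1$. So we have an isomorphism $\mathcal F\cong\mathcal F'$ over $\overline Y_1$ whose two pull-backs to $\overline Y_1\times_{\overline Y}\overline Y_1$ agree. We show that it descends uniquely.

Working Zariski locally and refining the covering, we may assume that $\overline Y$ is embedded in an affine test triple $\mathcal Y$. We may also assume that $\overline Y_1$ is induced by an affine étale covering $\mathcal Y_1\to\mathcal Y$. Faithfully flat descent for morphisms of coherent sheaves, applied over the $[\overline Y]^\lambda_\theta$, descends the isomorphism uniquely to the realizations on $\mathcal Y$.

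Its compatibility with the Taylor isomorphisms holds on the tube of $\overline Y_1$ in $\mathcal Y_1\times_{\mathcal S}\mathcal Y_1$. This tube is the base change, along $\mathcal Y_1\to\mathcal Y$, of the tube of $\overline Y$ in $\mathcal Y\times_{\mathcal S}\mathcal Y$. So the compatibility holds on the latter too. ∎

**Remark 4.4.** Theorem 4.2 contains [Sh1, Theorem 5.13]. Corollary 4.3 contains [Sh1, Theorem 5.14], and also [Sh1, Corollary 5.15] with the category of all triples as the auxiliary category there. Theorem 3.4 contains [Sh1, Theorem 5.16]. We did not use the integrality of $f$, the log smooth parameter, or the local freeness of $\mathcal E$.
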